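\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{qst}[theorem]{Question}
\newtheorem{thmlit}{Theorem}
\renewcommand{\thethmlit}{\Alph{thmlit}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{expl}[theorem]{Example}
\newtheorem{disc}[theorem]{Discussion}

\newcommand{\mch}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\Ldim}{\operatorname{Ldim}}
\newcommand{\lr}{\operatorname{lr}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{The frequency of approximations in Littlestone classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One clause of the Algorithmic Unstable Formula Theorem of Malliaris and Moran
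says that a class is Littlestone exactly when some learner returns a single
accurate hypothesis with probability bounded away from zero. We determine how
this probability decays with the Littlestone dimension $d$. It is always at
least $2^{-O(d)}$, with polynomial sample size. This improves the previous bound
$(d+2)^{-d}$ and is optimal up to the constant in the exponent. For finite
classes we also find the constant: the worst-case frequency is $2^{-d}$ up to a
factor polynomial in $d$. More precisely, a finite class whose half-graphs have
height at most $k$ is list replicable with lists of size $O(kd^4\log^2(2dk))$.
\end{abstract}

\maketitle

\section{Introduction}

A PAC learner, run twice on the same population, will usually give two accurate
answers, but it need not ever give the same answer twice. Bun, Livni and Moran
\cite{BLM} discovered that for Littlestone classes, the stable classes of model
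theory, exact repetition can be arranged. Malliaris and Moran \cite{MM} proposed
such ``frequent approximations'' as the algorithmic counterpart of definability
of types. Repetition is the first condition in their approximation theorem
\cite[\S 7]{MM}, and their Algorithmic Unstable Formula Theorem \cite[\S 8]{MM}
makes it equivalent to the absence of deep trees and of tall half-graphs.

Trees have a depth $d$, half-graphs have a height $k$, and repetition has a
frequency $\eta$, so the equivalence invites us to compare these numbers. The
frequency available in \cite{MM} is $2^{-2^{O(d)}}$. The best bound since, due
to Blondal, Hatami, Lalov and Tretiak \cite{BHLT}, is $(d+2)^{-d}$. In the other
direction, Chase, Chornomaz, Moran and Yehudayoff \cite{CCMY} found finite classes
on which no frequency above $2^{-d}$ is possible.

We prove two theorems. The first, Theorem \ref{t:all}, gives every Littlestone
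class a deterministic learner with polynomial sample size and frequency
\[ \eta\ \geq\ 2^{-23d}. \]
So the true order is $2^{-\Theta(d)}$. The proof is combinatorial and rests on a
rank constructed in \S\ref{s:rank}. The second, Theorem \ref{t:finite}, gives
every finite class, however large, frequency
\[ \eta\ \geq\ \frac{1}{C\,k\,d^4\log^2(2dk)}\ \geq\ \frac{1}{C'd^6\,2^d}. \]
So among finite classes the examples of \cite{CCMY} are extremal up to a
polynomial factor. This proof combines the same rank with half-graphs, Morse
theory and obstruction theory. We do not remove the polynomial factor, and for
infinite classes we do not obtain the base $2$; see \S\ref{s:future}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Background on Littlestone classes}

The domain $X$ is countable, so that no questions of measurability arise. A
\emph{hypothesis} is a function $X\to\{0,1\}$ and a \emph{class} is a set of
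hypotheses. We regard hypotheses as points of $[0,1]^X$, with the supremum norm
$\|\cdot\|$. The letters $C,C',C_0$ denote absolute constants.

An \emph{$m$-tree in} a class $G$ is a complete binary tree of depth $m$, with
points of $X$ at the internal nodes and members of $G$ at the leaves, such that
$g(x)=y$ whenever the branch to the leaf $g$ leaves the node $x$ in direction
$y$. The \emph{Littlestone dimension} $\Ldim(G)$ is the largest such $m$. If it
is finite, then each $x$ has a label $c_G(x)$ such that
\begin{equation}\label{e:soa}
\{g\in G: g(x)\neq c_G(x)\}\ \text{ is empty or has dimension less than }\Ldim(G).
\end{equation}
The \emph{standard optimal algorithm} (SOA) for a class $\mch$ predicts with
$c_G$, where $G$ consists of the members of $\mch$ consistent with the examples
so far (if there are none, it predicts $1$). It makes at most $\Ldim(\mch)$
mistakes on any sequence labeled by a member of $\mch$ \cite{Lit}.

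Throughout, $\mch$ is a class of Littlestone dimension $d$, with
$1\leq d<\infty$.

\begin{defn}
A \emph{half-graph of height $k$} in a class consists of points $x_1,\dots,x_k$
and members $h_1,\dots,h_k$ such that, for some $e\in\{0,1\}$, we have
$h_b(x_a)=e$ if and only if $b\leq a$. The \emph{half-graph height} of the class
is the largest such $k$.
\end{defn}

Binary search in a half-graph shows that the half-graph height of $\mch$
satisfies $k<2^{d+1}$. The VC dimension of the dual class, in which points act
as functions on $\mch$, is at most $k$, since a shattered set carries a
half-graph. We use uniform convergence in the following standard form; see
\cite{Tal}.

\begin{fact}\label{f:vc}
For a set system of VC dimension at most $v$, where $v\geq1$, and $t$ i.i.d.\
samples, the largest difference between the empirical and true measure of a set
has expectation at most $C\sqrt{v/t}$. With probability at least $1-\beta$ it is
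at most $C\sqrt{(v+\log(1/\beta))/t}$.
\end{fact}

\section{Background on repetition, and the question}

For a distribution $D$ on $X\times\{0,1\}$ and $p\in[0,1]^X$, let
$L_D(p)=\Ex_{(x,y)\sim D}|p(x)-y|$. Say $D$ is \emph{realizable} if
$\inf_{h\in\mch}L_D(h)=0$.

\begin{defn}[\cite{BLM,CMY}]
The class $\mch$ has \emph{approximations of frequency $\eta$} if for every
$\alpha>0$ there are a learning rule and a sample size such that, for each
realizable $D$, some hypothesis of loss at most $\alpha$ is output with
probability at least $\eta$. This is also called global stability.

The \emph{list replicability number} $\lr(\mch)$ is the least $L$ such that for
all $\alpha,\beta>0$ there are a learning rule and a sample size with the
following property. For each realizable $D$, some list of at most $L$
hypotheses, all of loss at most $\alpha$, contains the output with probability
at least $1-\beta$.
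\end{defn}

A list of size $L$ gives every frequency below $1/L$. Chase, Moran and Yehudayoff
\cite{CMY} proved conversely that the supremum of the attainable frequencies is
exactly $1/\lr(\mch)$. We may therefore state all results in terms of lists.
Three earlier theorems frame the problem.

\begin{thmlit}[{\cite[Theorems D and E]{CCMY}}]\label{t:lower}
The largest list replicability number of a class with $m$ members is
$1+\lfloor m/2\rfloor$.
\end{thmlit}

Taking $m=2^{d+1}-1$ gives a finite class of dimension at most $d$ with
$\lr=2^d$.

\begin{thmlit}[{\cite{BHLT}, as reported in \cite[\S 1.4]{Zh}}]\label{t:bhlt}
$\lr(\mch)\leq(d+2)^d$. Also $\lr(\mch)\leq2^{O(dv^*)}$, where $v^*$ is the dual
VC dimension.
\end{thmlit}

\begin{thmlit}[Zhang \cite{Zh}]\label{t:zhang}
If $X$ is finite, then $\lr(\mch)\leq805\ln(2|\mch|)\ln(2|X|)$.
\end{thmlit}

The bound in Theorem \ref{t:zhang} is sharp in its own parameters, but it is
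unbounded when $d$ is fixed. Zhang also shows that the largest value of $\lr$ on
finite classes is $2$ for $d=1$ and $4$ for $d=2$. In general, even for finite
classes, this leaves a gap between $2^d$ and $2^{\Theta(d\log d)}$.

\begin{qst}
Is $\lr(\mch)$ at most exponential in $d$? If so, is the base $2$?
\end{qst}

\section{A rank from majorities of trees}\label{s:rank}

We shall enlarge $\mch$ by repeatedly adding overwhelming majorities, and give
each majority a higher rank than its voters. This plan has a history. Families
with an overwhelming majority at every point are the good sets of Malliaris and
Shelah \cite{MS}. Related canonical hypotheses are obtained from irreducible
classes in \cite{GGKM,BHLT}. The closest antecedent is the work of Moran and Yan
\cite{MY} on private learning. They construct a rank which increases on passing
to the majority of a good family, and use it as a bonus in the empirical score.
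Their majorities tolerate dissent of order $1/d$, and their counting bounds are
accordingly of the form $O(d)^d$.

The new point is that the dissent we tolerate grows with the complexity of the
voters, and so does the gain in rank. Fix
\[ n=4d \qquad\text{and an integer}\qquad K\geq18n. \]

\begin{defn}\label{d:center}
Let $m\geq1$. A hypothesis $c$ is an \emph{$m$-center} of a class $G$ if there is
a finitely supported distribution on $m$-trees in $G$ such that, for a uniformly
random leaf $g$ of a random tree,
\[ \Pr[g(x)\neq c(x)]\leq m/K\qquad\text{for all }x\in X. \]
Let $F_0=\mch$. For $j\geq1$, let $F_j$ consist of all $m$-centers of $F_{j-m}$,
for $1\leq m\leq j$.
\end{defn}

\begin{expl}
If $\mch$ is the class of singletons of an infinite set, then the zero function
is a $1$-center: take a random pair from among $K$ fixed singletons.
\end{expl}

The next two lemmas say that the construction stops early, and that large
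classes have centers.

\begin{lemma}\label{l:height}
For $j<n$ there is no $(n-j)$-tree in $F_j$. Consequently $F_j=\emptyset$ for
$j\geq n$. Moreover, every $f\in F_j$ is within distance $j/K$ of $\conv\mch$.
\end{lemma}

\begin{proof}
A \emph{transcript of length $j$} is a finitely supported random sequence
$(x_1,y_1,\dots,x_j,y_j,h)$ with $h\in\mch$, in which each $y_i$ is a fair bit
independent of $(x_1,y_1,\dots,x_{i-1},y_{i-1},x_i)$. Its \emph{cost} is the
expected number of $i$ with $h(x_i)\neq y_i$. We claim that each $f\in F_j$ has a
transcript of length $j$ and cost at most $j^2/(2K)$ such that
\begin{equation}\label{e:near}
\Pr[h(x)\neq f(x)]\leq j/K\qquad\text{for all }x.
\end{equation}
For $j=0$ take $h=f$. Suppose $f$ is an $m$-center of $F_{j-m}$. Draw a tree as
in Definition \ref{d:center}, record a uniformly random branch, and continue with
a fresh copy of the transcript of the leaf reached. The union bound gives
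\eqref{e:near}. The leaf agrees with the branch, so the cost is at most
\[ m\cdot\frac{j-m}{K}+\frac{(j-m)^2}{2K}\leq\frac{j^2}{2K}. \]
This proves the claim, and with it the last sentence of the lemma.

Now suppose $F_j$ contains an $(n-j)$-tree, where $j<n$. The same construction,
applied to this one tree, gives a transcript of length $n$ and cost at most
$n^2/(2K)\leq n/36$. Let $A$ be the set of rounds in which the SOA errs on the
sequence $(x_i,h(x_i))$, and let $B=\{i:h(x_i)\neq y_i\}$. Then $|A|\leq n/4$ and
$\Ex|B|\leq n/36$.

As in \cite{BPS}, any fixed pair of sets $(A_0,B_0)$ defines a predictor. It runs
the SOA, reverses the SOA's answer in the rounds of $A_0$, and feeds the
resulting labels back to the SOA. It announces these labels, reversed once more
in the rounds of $B_0$. Its $i$th announcement depends only on $x_1,\dots,x_i$,
so it predicts all the $y_i$ with probability exactly $2^{-n}$. It does predict
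them all when $(A,B)=(A_0,B_0)$. Hence no value of $(A,B)$ has probability above
$2^{-n}$, and $(A,B)$ has entropy at least $n$ bits. But by subadditivity, and
concavity of the binary entropy function $\mathrm{H}$, its entropy is at most
\[ n\,\mathrm{H}(1/4)+n\,\mathrm{H}(1/36)<(0.812+0.184)\,n<n, \]
a contradiction.

Finally, if $j\geq n$ were least with $F_j\neq\emptyset$, there would be an
$m$-tree in some $F_{j-m}$ with $j-m<n$. Since $m\geq n-(j-m)$, this has just
been excluded.
\end{proof}

\begin{lemma}\label{l:count}
If a finite class $G$ has $\Ldim(G)\leq m$ and has no $\ell$-center for any
$\ell\geq1$, then $|G|\leq N_m:=\binom{K+m}{m}$.
\end{lemma}

\begin{proof}
We use induction on $m$, noting that subclasses of $G$ have no centers either.
The case $m=0$ is clear, so assume $\Ldim(G)=m\geq1$, and let $c=c_G$ be as in
\eqref{e:soa}. Consider the game in which one player picks an $m$-tree in $G$,
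the other picks a point $x$, and the payoff is the fraction of leaves differing
from $c$ at $x$. Up to duplicate strategies the game is finite. Its value exceeds
$m/K$, because $c$ is not an $m$-center. By the minimax theorem there is a
distribution $\nu$ on $X$ such that every $m$-tree in $G$ has a leaf $g$ with
$\nu(g\neq c)>m/K$.

Thus $G'=\{g\in G:\nu(g\neq c)\leq m/K\}$ contains no $m$-tree, and
$|G'|\leq N_{m-1}$. By \eqref{e:soa} and the inductive hypothesis,
\[ \frac mK\,|G\setminus G'|\leq\sum_{g\in G}\nu(g\neq c)
=\Ex_{x\sim\nu}\bigl|\{g\in G:g(x)\neq c(x)\}\bigr|\leq N_{m-1}. \]
So $|G|\leq(1+K/m)N_{m-1}=N_m$.
\end{proof}

Let $F=F_0\cup\dots\cup F_{n-1}$, and define the \emph{rank} of $f\in F$ by
$r(f)=\max\{j:f\in F_j\}$. The following is all we shall need about it.

\begin{prop}\label{p:rank}
Let $N=\binom{K+n}{n}$.
\begin{enumerate}
\item[(a)] $F\supseteq\mch$ has VC dimension $O(d)$, and each of its members is
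within $n/K$ of $\conv\mch$.
\item[(b)] If $V\subseteq F$ has more than $N$ members, then there are
$1\leq m<n$, a finitely supported distribution $\lambda$ on $V$, and $c\in F$
such that $r(c)\geq r(f)+m$ for all $f$ in the support of $\lambda$, and
$\Pr_{f\sim\lambda}[f(x)\neq c(x)]\leq m/K$ for all $x$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{l:height}, $F$ is a union of $n$ classes of VC dimension less than
$n$, so (a) follows from that lemma and the Sauer--Shelah lemma. For (b) we may
take $V$ finite. Since $\sum_{j<n}N_{n-1-j}=\binom{K+n}{n-1}\leq N$, there is a
$j$ such that $V$ has more than $N_{n-1-j}$ members of rank $j$. They form a
class of dimension at most $n-1-j$, which by Lemma \ref{l:count} has an
$m$-center $c$ for some $m$. Then $c\in F_{j+m}$. Let $\lambda$ be the law of the
random leaf.
\end{proof}

\section{Littlestone classes have exponentially frequent approximations}

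\begin{theorem}[All Littlestone classes]\label{t:all}
Every class of Littlestone dimension $d\geq1$ satisfies
\[ \lr(\mch)\leq\binom{76d}{4d}<2^{23d}. \]
The learning rule is deterministic and uses
$O\bigl(d^2(d+\log(1/\beta))/\alpha^2\bigr)$ examples. In particular, $\mch$ has
approximations of frequency $2^{-23d}$ from $O(d^3/\alpha^2)$ examples.
\end{theorem}

\begin{proof}
Take $K=18n$, so that $N=\binom{76d}{4d}\leq(19e)^{4d}\leq0.9\cdot2^{23d}$. Given
a sample with empirical distribution $\hat D$, the rule outputs a maximizer over
$f\in F$ of
\[ r(f)-\frac n\alpha L_{\hat D}(f). \]
A maximizer exists because this expression takes finitely many values.

Let $D$ be realizable. Put $s(f)=r(f)-\frac n\alpha L_D(f)$ and
$s^*=\sup_Fs$, so that $s^*\geq0$. Our list is
\[ V=\{f\in F:s(f)\geq s^*-\tfrac12\}. \]
Ranks are at most $n-1$, so every member of $V$ has loss at most $\alpha$. By
Fact \ref{f:vc} and Proposition \ref{p:rank}(a), with the stated sample size and
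with probability at least $1-\beta$ we have $|L_{\hat D}-L_D|\leq\alpha/(4n)$ on
all of $F$. In that event the output lies in $V$.

Suppose $|V|>N$, and take $m,\lambda,c$ from Proposition \ref{p:rank}(b). If
$c$ misclassifies an example, then so does $f\sim\lambda$ with probability at
least $1-m/K$. Hence
\[ L_D(c)\leq\frac{\Ex_\lambda L_D(f)}{1-m/K}
\leq\Ex_\lambda L_D(f)+\frac{\alpha m}{K-m}
\leq\Ex_\lambda L_D(f)+\frac{\alpha m}{17n}. \]
It follows that $s(c)\geq\Ex_\lambda s(f)+m-m/17>s^*$, which is absurd. So
$|V|\leq N$. For the last assertion take $\beta=1/10$.
\end{proof}

\begin{disc}
A center with dissent $m/K$ loses at most $m/17$ in the loss term of the score
and gains $m$ in rank. This is why we can afford a tolerance proportional to $m$.
In Lemma \ref{l:count} it replaces a product of the form $(1+K)^n$ by
$\prod_{m\leq n}(1+K/m)$, and the factorial so saved is the difference between
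$2^{O(d\log d)}$ and $2^{O(d)}$.
\end{disc}

\section{For finite classes the base is two}

\begin{theorem}[Finite classes]\label{t:finite}
If $\mch$ is finite, with Littlestone dimension $d\geq1$ and half-graph height
$k$, then
\[ \lr(\mch)\leq C\,k\,d^4\log^2(2dk). \]
\end{theorem}

Since $k<2^{d+1}$, comparison with Theorem \ref{t:lower} gives:

\begin{cor}
The largest list replicability number of a finite class of Littlestone dimension
at most $d$ lies between $2^d$ and $C'd^6\,2^d$.
\end{cor}

The classes of Theorem \ref{t:lower} have $k\leq m$ and $d\leq\log_2m$, so they
also show that the exponent of $k$ in Theorem \ref{t:finite} cannot be lowered.

Identifying points which $\mch$ does not distinguish, we may assume $X$ is
finite. Let $P=\conv\mch$. We shall show that the identity map of $P$ is close to
a map which factors through a complex of small dimension. The simplices of that
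complex will be our lists.

The use of Morse theory, with a bound on the number of nonnegative Hessian
directions, follows Frick, Hosseini, Myzelev, Narnapatti and Vasileuski
\cite{FHMNV}. Zhang \cite{Zh} was the first to turn such estimates into lists, by
a different carrier construction, and he also related $\lr(\mch)$ to a width of
$P$. Those estimates pay for the numbers of hypotheses and of points. Here the
rank takes the place of the first number and half-graphs take the place of the
second.

Fix $0<\eps\leq1/10$, and put
\[ t=\lceil C_0k/\eps^2\rceil,\qquad T=tn,\qquad \delta=T^{-5},\qquad K=nT^5, \]
where $C_0\geq4$ is chosen below. Let $F,r,N$ be as in Proposition \ref{p:rank}
for this $K$. Then $F$ is finite, and $\log N\leq n\log(K+1)=O(d\log(dk/\eps))$.
Each $f\in F$ is within $\delta$ of $P$. As $(k+1)\delta<1$, on any $k+1$ points
$f$ agrees with some member of $\mch$. So $F$ also has half-graph height $k$.

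For $S\in F^t$ let $\bar S\in[0,1]^X$ be the average of its entries. For a
distribution $\mu$ on $F$ let $\pi(\mu)=\sum_f\mu_ff$. By Fact \ref{f:vc} for the
dual of $F$, we can choose $C_0$ so that
\begin{equation}\label{e:sample}
\Ex_{S\sim\mu^t}\|\bar S-\pi(\mu)\|\leq\eps\qquad\text{for every }\mu.
\end{equation}

\subsection{Replacing centers by voters}
A \emph{move} is a pair $(c,\lambda)$, where $c\in F$ and $\lambda$ is a
distribution on members of $F$ of rank less than $r(c)$, such that
$\Pr_{f\sim\lambda}[f(x)\neq c(x)]\leq\delta$ for all $x$. It may be applied to a
position of a tuple whose entry is $c$, and it replaces that entry by a sample
from $\lambda$. A \emph{strategy} applies moves one at a time, each chosen with
knowledge of the past, and stops when it likes. Since ranks decrease, it makes at
most $T$ moves.

A strategy has little effect at any fixed point $x$. Half-graphs let us say the
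same of all points at once.

\begin{lemma}\label{l:moves}
If a strategy transforms $S\in F^t$ into the random tuple $S'$, then
$\Ex\|\bar S'-\bar S\|\leq\eps$.
\end{lemma}

\begin{proof}
Write $f_{i,0},f_{i,1},\dots$ for the successive entries in position $i$. A
\emph{pattern} consists of a bit $e$, a set $I$ of $2k$ positions, and numbers
$1\leq\ell_i<n$ for $i\in I$. There are at most $2T^{2k}$ patterns. A pattern
\emph{occurs} if each $i\in I$ is moved at least $\ell_i$ times and some point
$x$ satisfies
\begin{equation}\label{e:pattern}
f_{i,\ell}(x)\neq e\ \text{ for }\ell<\ell_i,\qquad f_{i,\ell_i}(x)=e
\qquad(i\in I).
\end{equation}
If no pattern occurs, then at each $x$ fewer than $2k$ entries change from $0$ to
$1$ and fewer than $2k$ from $1$ to $0$, so $\|\bar S'-\bar S\|\leq2k/t$.

Fix a pattern and an ordering of $X$. Call the moves which create the entries
$f_{i,\ell_i}$, $i\in I$, \emph{marked}. Just after the $a$th marked move, let
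$h_a$ be the entry it created. Let $x_a$ be the first point satisfying those
requirements in \eqref{e:pattern} which concern entries already seen, or the
first point of $X$ if there is none. Call any move, replacing $c$ by $f$,
\emph{exceptional} if $f(x_a)\neq c(x_a)$ for some previously chosen $x_a$. Given
the past, a move is exceptional with probability at most $2k\delta$.

Suppose the pattern occurs. Then every $x_a$ meets its requirements, so
$h_b(x_a)=e$ for $b\leq a$. Let $J$ be the set of $b$ such that no exceptional
move is ever made in the position of $h_b$. If $b\in J$ and $a<b$, then the entry
in that position when $x_a$ was chosen had value $1-e$ at $x_a$, and later moves
preserved this value. So $h_b(x_a)\neq e$. The indices in $J$ thus form a
half-graph in $F$. Hence $|J|\leq k$, and at least $k$ moves were exceptional.

This has probability at most $\binom Tk(2k\delta)^k\leq(T^2\delta)^k$. So some
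pattern occurs with probability at most $2(T^4\delta)^k\leq2/T$, and
$\Ex\|\bar S'-\bar S\|\leq2k/t+2/T\leq\eps$.
\end{proof}

Call a function on $F^t$ \emph{superharmonic} if no move, applied at any
position, increases its expected value. For a $1$-Lipschitz function
$\gamma:[0,1]^X\to\mathbb R$, let $\gamma^\sharp:F^t\to\mathbb R$ be the
pointwise infimum of all superharmonic functions lying above
$S\mapsto\gamma(\bar S)$. This is the envelope familiar from optimal stopping. It
is superharmonic, symmetric in the $t$ positions, and monotone in $\gamma$.

\begin{lemma}\label{l:envelope}
We have $\gamma(\bar S)\leq\gamma^\sharp(S)\leq\gamma(\bar S)+\eps$, and changing
one entry of $S$ changes $\gamma^\sharp(S)$ by at most $1/t$.
\end{lemma}

\begin{proof}
The supremum of $\Ex\gamma(\bar S')$ over all strategies starting at $S$ is a
superharmonic majorant. By Lemma \ref{l:moves} it is at most
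$\gamma(\bar S)+\eps$. Next fix a position $i$ and $f\in F$, and let $S^f$ be $S$
with its $i$th entry replaced by $f$. The function
$S\mapsto\gamma^\sharp(S^f)+1/t$ is also a superharmonic majorant, so it is at
least $\gamma^\sharp$.
\end{proof}

\subsection{A function with few unstable directions}
Let $Y$ be the open simplex of strictly positive distributions on $F$, and let
$Y_0=\{\mu\in Y:\mu_f\geq\eps/|F|\text{ for all }f\}$. Put
\[ \theta=\frac1{tN},\quad b=\ln\Bigl(1+\frac1\theta\Bigr),\quad
\omega(z)=\int_0^z\ln\Bigl(1+\frac y\theta\Bigr)dy,\quad
\tau=\frac1{|F|\ln(|F|/\eps)}. \]
Note that $b\geq1$, and that on $[0,1]$ we have $0\leq\omega'\leq b$ and
$\omega''(z)=1/(z+\theta)$. Define a smooth function on $Y$ by
\[ G_\gamma(\mu)=\Ex_{S\sim\mu^t}\gamma^\sharp(S)
+\frac\eps n\sum_{f\in F}\Bigl(r(f)\mu_f-\frac{\omega(\mu_f)}{4b}
+\tau\ln\mu_f\Bigr). \]
It is monotone in $\gamma$. The second term is at most $\eps$ on $Y$ and at least
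$-2\eps$ on $Y_0$. So by \eqref{e:sample} and Lemma \ref{l:envelope},
\begin{equation}\label{e:close}
G_\gamma\leq\gamma\circ\pi+3\eps\ \text{ on }Y,\qquad
G_\gamma\geq\gamma\circ\pi-3\eps\ \text{ on }Y_0.
\end{equation}
Finally let $R=4bn/\eps$ and
\begin{equation}\label{e:q}
q(\eps)=10R^2t=O\bigl(k\,d^4\,\eps^{-4}\log^2(dk/\eps)\bigr).
\end{equation}

\begin{lemma}\label{l:morse}
If $z$ is a regular value of $G_\gamma$, then $\{G_\gamma\geq z\}$ is empty or
has the homotopy type of a CW complex of dimension at most $q(\eps)$.
\end{lemma}

\begin{proof}
Let $\mu$ be a critical point, and let $f_1,\dots,f_t$ be independent samples
from $\mu$.

\emph{Few coordinates of $\mu$ are large.} Let $V=\{f:\mu_f\geq4\tau\}$ and
\[ s(f)=r(f)+\frac{nt}{\eps}\,\Ex\gamma^\sharp(f,f_2,\dots,f_t). \]
Criticality gives a constant $\kappa$ such that
$s(f)=\kappa+\omega'(\mu_f)/(4b)-\tau/\mu_f$ for all $f$. Hence
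$s\leq\kappa+\frac14$ on $F$ and $s\geq\kappa-\frac14$ on $V$. If $|V|>N$,
Proposition \ref{p:rank}(b) provides a move $(c,\lambda)$ with $\lambda$
supported on $V$. Superharmonicity then gives
$s(c)\geq\Ex_\lambda s+1\geq\kappa+\frac34$, a contradiction. So $|V|\leq N$.

\emph{The Hessian.} For $f,f'\in F$ define
\begin{align*}
\xi_f&=\gamma^\sharp(f,f_2,\dots,f_t)-\Ex_{f_1}\gamma^\sharp(f_1,f_2,\dots,f_t),\\
M_{ff'}&=t(t-1)\bigl(\Ex[\xi_f\mid f_2=f']-\Ex\xi_f\bigr).
\end{align*}
The symmetric matrix $M$ is obtained from
$t(t-1)\Ex\gamma^\sharp(f,f',f_3,\dots,f_t)$ by centering rows and columns with
respect to $\mu$. So on tangent vectors $w$, which have $\sum_fw_f=0$, the
Hessian of $G_\gamma$ is
\begin{equation}\label{e:hess}
w^{\mathsf T}Mw-\sum_f\frac{w_f^2}{\rho_f},\qquad\text{where}\quad
\frac1{\rho_f}=\frac\eps n\Bigl(\frac1{4b(\mu_f+\theta)}+\frac\tau{\mu_f^2}\Bigr).
\end{equation}
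Using the first summand of $1/\rho_f$ on $V$ and the second off $V$, we get
\[ \rho_f\leq R\,(\mu_f+\theta\,1_{f\in V}),\qquad\text{and so}\qquad
\sum_f\rho_f\leq R(1+1/t)\leq2R. \]

By Lemma \ref{l:envelope}, $|\xi_f|\leq1/t$, so $|M_{ff'}|\leq2t$. The $t-1$
variables $\Ex[\xi_f\mid f_i]-\Ex\xi_f$, for $2\leq i\leq t$, are the projections
of $\xi_f$ onto mutually orthogonal subspaces of $L^2$, and by symmetry they have
equal norms. Each therefore has second moment at most $1/(t^2(t-1))$. This says
that $\sum_{f'}\mu_{f'}M_{ff'}^2\leq t$ for every $f$. Hence
\[ \sum_{f,f'}\rho_f\rho_{f'}M_{ff'}^2
\leq\sum_f\rho_f\cdot R\bigl(t+\theta N\cdot4t^2\bigr)\leq10R^2t=q(\eps). \]
The left side is the sum of the squared eigenvalues of the symmetric matrix
$(\sqrt{\rho_f\rho_{f'}}\,M_{ff'})$. So at most $q(\eps)$ of these eigenvalues
are at least $1$, and \eqref{e:hess} is negative definite on a subspace of the
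tangent space of codimension at most $q(\eps)$.

\emph{Conclusion.} Since $G_\gamma\to-\infty$ at the boundary of $Y$, the set
$\{G_\gamma\geq z\}$ is compact. Its critical points form a compact subset of its
interior. A sufficiently $C^2$-small perturbation supported near that subset
makes all critical points nondegenerate, while preserving both the set and the
bound on the codimension. The negative of the perturbed function then has only
critical points of index at most $q(\eps)$ in this set. The lemma follows by
Morse theory \cite[Theorem 3.5 and the remark following it, Corollary 6.8]{Mil}.
\end{proof}

\subsection{Halving the dimension}
The next lemma is purely topological. For a finite set $\Lambda$, let
$\Delta(\Lambda)$ be the simplex with vertex set $\Lambda$; a superscript $(m)$
denotes the $m$-skeleton. The \emph{singular complex} of a space is the CW
complex with one cell for each singular simplex, glued along faces
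\cite[\S 2.1]{Hat}. The reader may think of $\Lambda$ as a set of labels, and of
$C_\sigma$ below as the region where the labels in $\sigma$ may not be used
together.

\begin{lemma}\label{l:halve}
Let $Y$ be a space with singular complex $Z$, and let $m\geq3$. For each nonempty
$\sigma\subseteq\Lambda$ let $C_\sigma\subseteq Y$, and assume:
\begin{enumerate}
\item[(i)] $C_\sigma\subseteq C_{\sigma'}$ whenever $\sigma\subseteq\sigma'$;
\item[(ii)] $H^j(Y,C_\sigma;A)=0$ for all $\sigma$, all $j>m$ and all abelian
groups $A$;
\item[(iii)] there is a continuous $w:Y\to\Delta(\Lambda)$ with
$y\notin C_{\operatorname{supp}w(y)}$ for all $y$.
\end{enumerate}
For a singular simplex $e$, let
$\Lambda(e)=\{a\in\Lambda:\operatorname{im}e\not\subseteq C_{\{a\}}\}$. Then there
is a continuous map $Z^{(2m-2)}\to\Delta(\Lambda)^{(m)}$ taking each closed cell
$e$ into $\Delta(\Lambda(e))$.
\end{lemma}

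\begin{proof}
Let $\Sigma(e)=\{\sigma:\operatorname{im}e\not\subseteq C_\sigma\}$. By (i) and
(iii) this is a nonempty simplicial complex with vertex set $\Lambda(e)$. For
$i\geq m$ put
\[ \Sigma_i(e)=\Delta(\Lambda(e))^{(m)}\cup\Sigma(e)^{(i)}. \]
This complex is $(m-1)$-connected, since its $m$-skeleton is that of a simplex.
If $e'$ is a face of $e$, then $\Sigma_i(e')\subseteq\Sigma_i(e)$.

By downward induction on $i\geq m$, we construct a map $w_i$ on $Z^{(i+m-2)}$
taking each closed cell $e$ into $\Sigma_i(e)$. The case $i=m$ is the lemma. For
$i\geq\max(m,|\Lambda|)$, compose the canonical map $Z\to Y$ with $w$. Now let
$w_i$ be given, with $i>m$, and put $\ell=i+m-3$. Thus $w_i$ is defined on
$Z^{(\ell+1)}$, and we need $w_{i-1}$ on $Z^{(\ell)}$.

\emph{One simplex at a time.} For an $i$-simplex $\sigma$ of $\Delta(\Lambda)$,
let $p_\sigma:\Delta(\Lambda)^{(i)}\to S_\sigma\cong S^i$ collapse everything
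outside the interior of $\sigma$ to a base point. Let $Z_\sigma\subseteq Z$ be
the singular complex of $C_\sigma$. The map $p_\sigma w_i$ sends
$Z_\sigma^{(\ell+1)}$ to the base point. The successive obstructions to deforming
it, relative to that subcomplex, to a map constant on $Z^{(\ell)}$ lie in
\[ H^j\bigl(Z^{(\ell+1)},Z_\sigma^{(\ell+1)};\pi_j(S^i)\bigr)
=H^j\bigl(Y,C_\sigma;\pi_j(S^i)\bigr),\qquad i\leq j\leq\ell. \]
These groups vanish by (ii). So for each $\sigma$ we may fix a null-homotopy of
$p_\sigma w_i$ on $Z^{(\ell)}$ which is stationary on $Z_\sigma^{(\ell)}$.

\emph{All simplices together.} Let $\Pi(e)$ be the product of the spheres
$S_\sigma$ over the $i$-simplices $\sigma\in\Sigma(e)$. We view it inside the
product over all $i$-simplices, with the other coordinates at their base points.
Let $E(e)$ be the homotopy fiber of $p=(p_\sigma):\Sigma_i(e)\to\Pi(e)$. It
consists of the pairs formed by a point $u\in\Sigma_i(e)$ and a path in $\Pi(e)$
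from $p(u)$ to the base point. These spaces are nested along faces, and constant
paths embed $\Sigma_{i-1}(e)$ in $E(e)$. The map $w_i$ and the null-homotopies
together define a map $W$ on $Z^{(\ell)}$. It takes each closed cell $e$ into
$E(e)$, since $e$ lies in $Z_\sigma$ whenever $\sigma\notin\Sigma(e)$.

The pair $(\Sigma_i(e),\Sigma_{i-1}(e))$ is $(i-1)$-connected and
$\Sigma_{i-1}(e)$ is $(m-1)$-connected. So by \cite[Proposition 4.28]{Hat}, in
degrees at most $(i-1)+(m-1)=\ell+1$ the homotopy groups of the pair are those of
its quotient, which is the wedge of the relevant spheres $S_\sigma$. The wedge
and the product have the same homotopy groups in degrees at most $2i-2$, and
$2i-2\geq\ell+1$. Hence
\[ p_*:\pi_j(\Sigma_i(e),\Sigma_{i-1}(e))\to\pi_j(\Pi(e)) \]
is an isomorphism for $j\leq\ell+1$. Compare the exact sequences of the pair and
of the fibration. By the five lemma, $\Sigma_{i-1}(e)\to E(e)$ is an isomorphism
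on $\pi_j$ for $j\leq\ell$. So the pair $(E(e),\Sigma_{i-1}(e))$ is
$\ell$-connected.

Now deform $W$ by induction over the cells of $Z^{(\ell)}$. On the boundary of a
cell $e$, the homotopy already constructed stays in $E(e)$ and ends in
$\Sigma_{i-1}(e)$, by nestedness. Since $\dim e\leq\ell$, it extends over $e$
with the same two properties. The end of this homotopy is $w_{i-1}$.
\end{proof}

\begin{prop}\label{p:step}
Let $m\geq q(\eps)+1$ be an integer. Let $Q$ be a finite simplicial complex of
dimension at most $2m-2$, and let $\phi:Q\to P$ be continuous. Then there are a
finite complex $Q'$ of dimension at most $m$ and continuous maps $\psi:Q\to Q'$
and $\phi':Q'\to P$ with $\|\phi'\psi(u)-\phi(u)\|\leq12\eps$ for all $u\in Q$.
\end{prop}

\begin{proof}
Let $\Lambda\subseteq P$ be a finite $\eps$-net. For nonempty
$\sigma\subseteq\Lambda$ let $\gamma_\sigma(p)=\max_{a\in\sigma}\|p-a\|$. By
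Sard's theorem the finitely many functions $G_{\gamma_\sigma}$ have a common
regular value $z\in(6\eps,7\eps)$. Put
$C_\sigma=\{G_{\gamma_\sigma}\geq z\}\subseteq Y$.

We check the hypotheses of Lemma \ref{l:halve}. Monotonicity in $\gamma$ gives
(i). Lemma \ref{l:morse} gives (ii), as $Y$ is contractible. For (iii), take
$w(\mu)_a$ proportional to $\max(0,3\eps-\|\pi(\mu)-a\|)$. These weights do not
all vanish, since $\pi(\mu)$ is within $\delta\leq\eps$ of $P$. If $\sigma$ is
their support, then $G_{\gamma_\sigma}(\mu)\leq6\eps<z$ by \eqref{e:close}.

Subdivide $Q$ until $\phi$ varies by at most $\eps$ on each simplex, and order
its vertices. For each vertex $v$ choose $\mu_v\in Y_0$ with
$\|\pi(\mu_v)-\phi(v)\|\leq\eps$. To do so, write $\phi(v)$ as a mixture of
members of $\mch$, and mix in the uniform distribution on $F$ with weight $\eps$.
Extending affinely turns each simplex of $Q$ into a singular simplex of $Y_0$,
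and so defines a map $Q\to Z^{(2m-2)}$. Let $\psi$ be its composition with the
map of Lemma \ref{l:halve}, let $Q'=\Delta(\Lambda)^{(m)}$, and let $\phi'$ be
the affine extension of the inclusion $\Lambda\subseteq P$.

Suppose $u$ lies in a simplex of $Q$ corresponding to $e$, and let
$a\in\Lambda(e)$. Some $\mu\in\operatorname{im}e\subseteq Y_0$ lies outside
$C_{\{a\}}$, so $\|\pi(\mu)-a\|\leq10\eps$ by \eqref{e:close}. Also
$\|\pi(\mu)-\phi(u)\|\leq2\eps$. Thus every $a\in\Lambda(e)$ is within $12\eps$
of $\phi(u)$, and so is their convex combination $\phi'\psi(u)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:finite}}
Let $\eps_j=10^{-3}\,2^{-j/5}$ for $j\geq0$, so that $\sum_j12\eps_j<1/10$. By
\eqref{e:q} there is an integer $L=O(kd^4\log^2(2dk))$ such that
\[ m_j:=2^jL+2\geq q(\eps_j)+1\qquad\text{for all }j\geq0. \]
Note that $m_{j+1}=2m_j-2$. Choose $J$ with $m_J\geq|X|$, and begin with the
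identity map of a triangulation of the polytope $P$. Apply Proposition
\ref{p:step} with $(\eps_j,m_j)$ for $j=J-1,\dots,0$ in turn. We obtain a finite
complex $Q$ of dimension at most $L+2$ and continuous maps
\[ P\xrightarrow{\ \psi\ }Q\xrightarrow{\ \phi\ }P,\qquad
\|\phi\psi(p)-p\|\leq1/10\ \text{ for all }p\in P. \]
Subdivide $Q$ so that $\phi$ varies by at most $1/10$ on each simplex. For each
vertex $v$, let $f_v$ be a hypothesis obtained by rounding $\phi(v)$. Write
$\psi_v(p)$ for the barycentric coordinate of $\psi(p)$ at $v$. If $\psi_v(p)>0$,
then $\|f_v-p\|\leq\frac12+\frac1{10}+\frac1{10}<\frac34$. Therefore
\begin{equation}\label{e:round}
\psi_v(p)>0\quad\Longrightarrow\quad L_D(f_v)\leq4L_D(p)\ \text{ for every }D.
\end{equation}

Fix $\alpha,\beta>0$. For any distribution $D$ on $X\times\{0,1\}$, let
$p(D)\in P$ be the mixture in which $h\in\mch$ has weight proportional to
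\[ \max\Bigl(0,\ \min_{h'\in\mch}L_D(h')+\frac\alpha4-L_D(h)\Bigr). \]
It depends continuously on $D$, and $L_D(p(D))\leq\alpha/4$ when $D$ is
realizable. Given a sample with empirical distribution $\hat D$, the rule outputs
$f_v$ for a vertex $v$ maximizing $\psi_v(p(\hat D))$. The maximum is at least
$1/(L+3)$.

For realizable $D$, take the list $\{f_v:\psi_v(p(D))>0\}$. It has at most $L+3$
members, and by \eqref{e:round} each has loss at most $\alpha$. The finitely many
functions $D\mapsto\psi_v(p(D))$ are uniformly continuous on the compact simplex
of all distributions. So for a large enough sample size, independent of $D$, with
probability at least $1-\beta$ each of them differs at $D$ and $\hat D$ by less
than $1/(L+3)$. In that event the output is in the list. Thus
$\lr(\mch)\leq L+3$. \qed

\begin{disc}
Trees and half-graphs are interchangeable in the qualitative theorem of
\cite{MM}. In Theorem \ref{t:finite} they have separate roles. Trees bound the
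rank, and through it the effective support of a critical point; this costs only a
polynomial in $d$. Half-graphs bound the number of samples needed to describe a
mixture of hypotheses, and all of the exponential growth enters there. In
particular, a finite class with half-graphs of polynomial height has
approximations of inverse polynomial frequency.
\end{disc}

\section{Some notes for future work}\label{s:future}

We close with three questions which our arguments leave open.

(1) Is $\lr(\mch)\leq2^d$? By Theorem \ref{t:lower} this would be exact, and for
finite classes it holds when $d\leq2$ \cite{Zh}.

(2) Does Theorem \ref{t:finite} hold for infinite classes? Its list size is
independent of the size of the class, but its sample size comes from compactness
and may depend on the class. A version of Lemma \ref{l:halve} with uniform
control on the maps seems to be what is missing.

(3) Can the half-graph height in Theorem \ref{t:finite} be replaced by the dual
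VC dimension? Only Lemma \ref{l:moves} uses half-graphs in an essential way.

\end{document}
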